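\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cnj}[thm]{Conjecture}

\newcommand{\Step}[1]{\medskip\noindent{\it Step #1.}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frakj}{\mathfrak{j}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\uU}{\mathbf{U}}
\newcommand{\uAut}{\mathbf{Aut}}
\newcommand{\uGL}{\mathbf{GL}}
\newcommand{\uPGL}{\mathbf{PGL}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\Tr}{Tr}
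\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\dv}{div}

\title{The Purity Conjecture for Classical Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a regular local ring in which $2$ is invertible, and let $G$ be a
reductive $R$-group of classical type. We show that a $G$-torsor over the
fraction field of $R$ extends to $R$ as soon as it extends to all localizations
at primes of height one. The dimension of $R$ is arbitrary, and $R$ may be
ramified of mixed characteristic.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a smooth affine group scheme over a regular domain $R$ with fraction
field $K$. A class in $\HH^1(K,G)$ is \emph{unramified} if it comes from
$\HH^1(R_\frakp,G)$ for every prime $\frakp$ of height one. The following
conjecture originates in a question of Colliot-Th\'el\`ene and Sansuc
\cite{CTS79}.

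\begin{cnj}[Purity]
If $R$ is local and $G$ is reductive, then every unramified class lies in the
image of $\HH^1(R,G)\to\HH^1(K,G)$.
\end{cnj}

\noindent Thus purity describes the image of the map whose injectivity is the
Grothendieck--Serre conjecture. Injectivity is now known for all unramified
$R$ \cite{FP,Liu}, but much less is known about the image. Purity holds in
dimension $2$ \cite{CTS79}. For rings containing a field, it was proved for
most classical groups in characteristic $0$ \cite{Pan10}, and for orthogonal
groups and groups of type $G_2$ in characteristic different from $2$
\cite{OP,PP,CP}. Antieau and Williams \cite{AW} treat $\uPGL_n$ and show that
purity fails over non-local bases. See \cite[\S4]{EKW} for a survey.

\medskip

Here we settle the conjecture for classical groups when $2$ is invertible.

\begin{thm}[Theorem~\ref{TH:main}]\label{TH:intro}
Let $R$ be a regular local ring with $2\in R^\times$, and let $G$ be one of
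the following:
\begin{enumerate}
\item a reductive $R$-group whose simple factors are of type $A_n$, $B_n$,
$C_n$, $D_n$ (not trialitarian) or $G_2$;
\item the unitary group $\uU(A,\sigma)$ or the automorphism group
$\uAut(A,\sigma)$ of an Azumaya $R$-algebra with involution.
\end{enumerate}
Then every unramified class in $\HH^1(K,G)$ comes from $\HH^1(R,G)$.
\end{thm}

No isotropy is assumed, and all isogeny types are allowed. The other
exceptional types and residue characteristic $2$ are not reached by our method.

\medskip

The central case is $G=\uU(A,\sigma)$, where an unramified hermitian form must
be extended from $K$ to $R$. We first extend its Witt class
(Theorem~\ref{TH:Witt}). This was done by S.~Gille \cite{SG1,SG2} over a field,
by S.~Gille and Panin \cite{GP} for rings smooth over a discrete valuation
ring, and by Bayer-Fluckiger, First and Parimala \cite[Theorem~9.7]{BFP} when
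$\dim R=2$, or $\dim R\le4$ and $A$ has odd index. Those proofs rest on the
Gersten--Witt complex. We proceed instead by successive approximation along a
filtration $F^n$ of the Witt group. An unramified class in $F^n$ is realized,
after an odd-degree extension, as a fibre of a hermitian bundle on a smooth
projective $R$-scheme, \emph{all} of whose fibres over extensions of $K$ lie in
$F^n$. Moving a zero-cycle on this scheme extends the class modulo $F^{n+1}$.

The form over $R$ obtained in this way is too large, and hyperbolic summands
have to be split off (Theorem~\ref{TH:isotropy}). For quadratic forms this is
a recent theorem of Tursunbaev \cite{Tur}, whose proof ends with Springer's
theorem on odd-degree extensions. For hermitian forms, Springer's theorem on
isotropy is unavailable even over fields. We use a substitute in which isotropy
at all residue fields is part of the hypothesis (Proposition~\ref{PR:gluing}).

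Several ideas are borrowed. The two-stage plan is the one used for orthogonal
groups in \cite{OP,PP}. The moving lemma is that of Panin--Pimenov \cite{PP}, in
the form found by Tursunbaev. The dilation lemma goes back to Quillen
\cite{Qui}, and a version of it is central in \cite{Liu}. The passage from
adjoint groups to general ones through purity for norms follows Panin
\cite{Pan10,Pan21}.

\medskip

Sections~\ref{sec:prelim} and~\ref{sec:moving} contain background and the
moving lemma. Section~\ref{sec:spread} places an unramified form in a smooth
projective family, and Section~\ref{sec:filtration} carries out the
approximation. Section~\ref{sec:Witt} deals with signatures and obtains purity
for Witt groups. Isotropy is treated in Section~\ref{sec:isotropy}, and
Theorem~\ref{TH:intro} is proved in Section~\ref{sec:purity}.

\subsection*{Notation}
Throughout, $2$ is invertible and cohomology is \'etale. The residue field at a
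point $y$ is $k(y)$. For a semilocal ring $R$, we write $R(t)$ for the
localization of $R[t]$ at the polynomials that are nonzero modulo every maximal
ideal; its residue fields are infinite. The fundamental ideal of the Witt ring
of a field $L$ is $I(L)$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Standard Rings}
We call $R$ \emph{standard} if it is a regular semilocal domain, essentially of
finite type over $\Z[1/2]$, whose maximal ideals all have the same residue
characteristic. Then $R(t)$ and the connected finite \'etale $R$-algebras are
standard as well. Unless stated otherwise, $R$ is standard and not a field, and
$K$ is its fraction field.

If the residue fields of $R$ are infinite, then finitely many nonempty open
conditions on fibres of $\bbA^N_R$ can be met by a single $R$-point. This is
what we mean by a \emph{general} choice over $R$.

\begin{thm}[Gabber, {\cite[Theorems~2.1, 2.4]{IT}}]\label{TH:Gabber}
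Let $Z$ be an integral projective $R$-scheme and $Z'\subsetneq Z$ a closed
subset. There is a projective, generically finite morphism $Y\to Z$ of odd
degree, with $Y$ regular and integral, such that the preimage of $Z'$ lies in a
strict normal crossings divisor.
\end{thm}

\begin{lem}\label{LM:poly}
Let $g\in R[t]$ be a unit of $R(t)$ and let $n>\deg g$. There is a monic
$P\in R[t]$ of degree $n$, separable over $K$, such that $P(0)\in R^\times$ and
$g$ is a unit modulo $P$.
\end{lem}

\begin{proof}
Modulo each maximal ideal, take the monic polynomial of degree $n$ of the form
$1+ct^jg$. Lift these to $R[t]$. The lift may be changed by elements of the
Jacobson radical, which is infinite, so its discriminant can be made nonzero.
\end{proof}

\begin{lem}\label{LM:modules}
Let $B$ be an Azumaya $R$-algebra. Then $K_0(B)\to K_0(B_K)$ is bijective, and
every finite $B_K$-module comes from a projective $B$-module, unique up to
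isomorphism.
\end{lem}

\begin{proof}
As $R$ is connected and semilocal, the finite projective $B$-modules are the
powers of a single indecomposable one. Thus $K_0(B)\cong\Z$. It surjects onto
$K_0(B_K)\cong\Z$, because finite $B$-modules have finite projective
resolutions.
\end{proof}

\subsection{Hermitian Spaces}
Fix an Azumaya $R$-algebra with involution $(A,\sigma)$, of any type, as in
\cite[\S1.1]{BFP}, and $\varepsilon\in\{\pm1\}$. A \emph{space} over an
$R$-algebra or $R$-scheme $B$ is a unimodular $\varepsilon$-hermitian form on a
finite locally projective $A_B$-module. The Witt group of spaces is $W_A(B)$.
If the centre of $A$ is $R\times R$, then spaces are hyperbolic and determined
by their modules, and Lemma~\ref{LM:modules} gives all that we shall claim
about them. We therefore take the centre to be connected.

Let $V$ be a valuation ring over $R$, and consider a space $f$ over its
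fraction field. A \emph{lattice} is a finite spanning $A_V$-submodule $P$. It is
projective, and its dual lattice is denoted $P^\#$. We call $P$ \emph{integral}
if $P\subseteq P^\#$, and we call $f$ \emph{unramified at $V$} if it has a
self-dual lattice. For integral lattices $P$ and $Q$, put
\[
P*Q=P+(Q\cap P^\#).
\]
Its dual is $P+(Q^\#\cap P^\#)$. Hence $P*Q$ is integral, lies between $P$ and
$P^\#$, and is self-dual if $P$ or $Q$ is.

If $V$ is discrete with uniformizer $t$, then $f\cong f_1\perp\langle t\rangle
f_2$ for spaces $f_1,f_2$ over $V$. The Witt classes of their reductions are the
\emph{first} and \emph{second residues}. They depend only on the Witt class of
$f$, and $f$ is unramified if and only if the second residue vanishes
\cite[Example~3.3, Lemma~5.4]{BFP}. A space or Witt class over $K$ is
\emph{unramified} if it is so at all height one primes of $R$.

\section{A Moving Lemma}\label{sec:moving}

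The construction below is that of \cite[Lemma~2.1]{Tur}; we need to keep track
of the cycle class. Chow groups of $R$-schemes are those of
\cite[\S20.1]{Ful}.

\begin{prp}\label{PR:moving}
Suppose that $R$ has infinite residue fields. Let $M$ be a smooth projective
$R$-scheme, and let $Z$ be the closure of a point $y\in M$.
\begin{enumerate}
\item[(i)] If $y$ is closed in $M_K$, then an odd multiple of $[Z]$ is
rationally equivalent to an integral combination of cycles $u_*[T]$, where $T$
is finite \'etale over $R$ and $u:T\to M$ is an $R$-morphism.
\item[(ii)] If $y$ is closed in the fibre over a height one prime, then an odd
multiple of $[Z]$ is rationally equivalent to $0$.
\end{enumerate}
\end{prp}

\begin{proof}
Put $i=0$ in (i) and $i=1$ in (ii). By Theorem~\ref{TH:Gabber}, it suffices to
treat the image of $[Y]$, where $Y\to M$ is projective and $Y\to\Spec R$ is a
local complete intersection morphism of virtual relative dimension $-i$. We
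induct on the largest dimension $r$ of a closed fibre of $Y$.

Embed $Y$ in $M'=M\times\bbP^N$, which we may take of constant relative
dimension $m\geq2$. The embedding is regular of codimension $c=m+i$. Let
$b:B\to M'$ be the blow-up of $Y$ and $E$ its exceptional divisor. Choose a very
ample class $L$ on $M'$ with $b^*L-E$ very ample, and let $Y'$ be the
intersection of $c$ general members of $|b^*L-E|$. Since $B$ is a local complete
intersection, it is Cohen--Macaulay, so these members form a regular sequence.
Thus $Y'$ satisfies the same hypotheses as $Y$. From $b_*E^j=0$ for $0<j<c$ and
$b_*E^c=(-1)^{c-1}[Y]$, we get
\[
[Y]=L^c-b_*[Y'].
\]
By Bertini's theorem, $L^c$ is represented by a finite \'etale $R$-scheme if
$i=0$, and by the empty scheme if $i=1$.

The closed fibres of $E$ have dimension at most $r+c-1$, so those of $Y'\cap E$
have dimension at most $r-1$. Outside $E$, the scheme $B$ is smooth of relative
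dimension $m$. There, $Y'$ is \'etale along its closed fibres if $i=0$, and has
empty closed fibres if $i=1$. If $r>0$, the induction hypothesis applies to
$Y'$. If $r=0$, then $Y'$ is finite \'etale or empty, by properness.
\end{proof}

\section{Spreading Out Unramified Spaces}\label{sec:spread}

\begin{prp}\label{PR:spread}
Suppose that $R$ has infinite residue fields, and let $f$ be an unramified space
over $K$. There are an odd-degree extension $K'/K$, a smooth projective
$R$-scheme $M$, a space $\calE$ over $M$ and $y\in M(K')$ such that
$\calE(y)\cong f_{K'}$.
\end{prp}

\begin{proof}
A \emph{model} of a finite extension of $K$ is an integral projective $R$-scheme
with that function field.

\Step{1} We show that $f$ is unramified at every codimension one point of every
normal model of $K$. Let $(O,\frakm)$ be a regular local $R$-algebra with
fraction field $K$ and dimension $d\ge2$, such that $f$ is unramified at its
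height one primes. We claim that $f$ is unramified at the $\frakm$-adic order
valuation.

If $d=2$, choose self-dual lattices at the height one primes, almost all induced
by one $A_O$-module. Their intersection is reflexive, hence projective, and is a
space over $O$. If $d>2$, let $a,b$ be part of a regular system of parameters
and let $O_1$ be the localization of $O[a/b]$ at $\frakm O[a/b]$. This ring is
regular of dimension $d-1$ and has the same order valuation as $O$. Its height
one primes lie over primes of height at most $2$, so $f$ is unramified at them.
The claim follows by induction.

Consequently the hypothesis on $O$ passes to all local rings of the blow-up of
$\frakm$. Every valuation under consideration is reached after finitely many
such quadratic transforms \cite[Proposition~3]{Abh}.

\Step{2} By Lemma~\ref{LM:modules}, $f$ comes from a possibly degenerate form
$P\to P^*$ on a projective $A$-module. Blow up the ideals of minors of this
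$R$-linear map and apply Theorem~\ref{TH:Gabber}. We obtain a regular model $Y$
of an odd-degree extension $K'$, on which these ideals are invertible and
supported on a strict normal crossings divisor. We show that $f$ comes from a
space over the henselization $O$ of $Y$ at any point.

For a suitable regular system of parameters $t_1,\dots,t_d$ of $O$, the map
$P_O\to P_O^*$ has a Smith normal form with monomial entries. Divide the form by
the first entry. Its reduction is then nonzero, and a complement of the radical
lifts to a unimodular orthogonal summand. Repeating this on the orthogonal
complement, we get, over the fraction field of $O$,
\[
f\cong\mathop{\perp}_{J\subseteq\{1,\dots,d\}}\langle t_J\rangle f_J,
\qquad t_J=\prod_{j\in J}t_j,
\]
with spaces $f_J$ over $O$. By Step~1, the second residue along $t_j=0$ is zero.
Taking residues along the remaining parameters in turn, we see that the closed
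fibre of $f_J$ is hyperbolic whenever $j\in J$. As $O$ is henselian, $f_J$ is
hyperbolic for all $J\ne\emptyset$, and the factors $\langle t_J\rangle$ can be
dropped.

\Step{3} We show that $f_{K'}$ is unramified at every valuation ring $V$ of $K'$
containing $R$. The rank of $V$ is finite, and we induct on it. Let $\frakp$ be
the largest non-maximal prime. Take a $V$-lattice that becomes self-dual over
$V_\frakp$ and intersect it with its dual. The result is an integral lattice $P$
such that $P^\#/P$ is killed by some $\pi\notin\frakp$. By Step~2 there is a
self-dual lattice $Q$ over the henselization $V^h$. Since $V/\pi=V^h/\pi$, the
self-dual lattice $P_{V^h}*Q$ descends to $V$.

\Step{4} A coherent spanning $A$-submodule of the constant sheaf $f_{K'}$ on a
model of $K'$ determines a lattice for each $V$. Call such a collection of
lattices a \emph{system}. After blowing up, finitely many systems are given by
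locally free sheaves on a common normal model. Hence systems are stable under
sums, duals and intersections, and a system is self-dual on an open subset of
the Riemann--Zariski space of $K'$ over $R$.

That space is quasi-compact. By Step~3, there are thus systems $Q_1,\dots,Q_k$
of which at least one is self-dual at each $V$. Replacing $Q_j$ with
$Q_j\cap Q_j^\#$, we make them integral. Then $(\cdots(Q_1*Q_2)*\cdots)*Q_k$ is
self-dual everywhere. So $f_{K'}$ extends to a space $\calE_X$ on a model $X$ of
$K'$. Let $r$ be its reduced rank.

\Step{5} Choose an embedding $X\subseteq\bbP^e_R$ and a surjection
$A^N\otimes\calO_X\to\calE_X(1)$. Regard $X$ as lying in $\bbP^a_R$ for some
$a\ge e$. Let $D\to\bbP^a_R$ be the scheme of $\calO(2)$-valued
$\varepsilon$-hermitian forms on $A^N$ of reduced rank exactly $r$. It is smooth
and carries the space $\calE=(A^N/\mathrm{radical})(-1)$. By construction, there
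is a closed immersion $X\to D$ along which $\calE$ restricts to $\calE_X$.

Compactify $D$ in the weighted projective space in which the coordinates of
$\bbP^a$ have weight $1$ and the coefficients of the form have weight $2$. On
the boundary, either the former all vanish or the rank is less than $r$. The
fibrewise codimension of these loci tends to infinity with $a$ and $N$, both of
which may be increased while $e$ is fixed. Make it larger than $2e+1$.

The tangent spaces of the closed fibres of $X$ have dimension at most $e$. In a
smooth variety of dimension greater than $2e$ over an infinite field, a general
hypersurface section of large degree containing such a subscheme is smooth
\cite{KA}. In large degree, hypersurfaces containing the closed fibres of $X$
lift to hypersurfaces containing $X$. Cut $D$ down in this way to relative
dimension $2e+1$. The intersection $M$ misses the boundary and is smooth along
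its closed fibres, so it is smooth and projective over $R$.
\end{proof}

\section{A Filtration of the Witt Group}\label{sec:filtration}

In this section, $K$ has characteristic $0$ and $R$ has infinite residue fields.
For a field $L\supseteq K$, let $F^n(L)\subseteq W_A(L)$ be generated by the
trace transfers
\[
\Tr_{L'/L}\bigl(I^n(L')\cdot W_A(L')\bigr),\qquad [L':L]<\infty .
\]
These groups are stable under scalar extension and transfer, and
$I(L)F^n(L)\subseteq F^{n+1}(L)$. In particular, a quadratic form acts on
$F^n/F^{n+1}$ through its rank modulo~$2$.

\subsection{Rational Equivalence}

\begin{lem}\label{LM:reciprocity}
Let $\calE$ be a space over a projective $K$-scheme $M$ such that
$\calE(y)\in F^n(k(y))$ for all closed points $y$. Then
$y\mapsto\Tr_{k(y)/K}\calE(y)$ induces a homomorphism
$\psi:\mathrm{CH}_0(M)\to F^n(K)/F^{n+1}(K)$.
\end{lem}

\begin{proof}
On cycles, $\psi$ commutes with push-forward by the last remark. So we may assume
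that $M$ is a smooth curve with a finite map $t:M\to\bbP^1$, and must compare
the fibres over $0$ and $1$. Let $\Spec B=t^{-1}(\bbA^1)$. Choose an element $s$
of the invertible $B$-module $\mathrm{Hom}_{K[t]}(B,K[t])$ whose zero scheme
$\Spec E$ is reduced and misses both fibres. Let $\theta\in E$ be the image of
$t$.

Composing the form of $\calE_B$ with $s$ gives a form $q$ over $K[t]$. The
cokernel of $q$ is isomorphic to $\calE_E$. The induced pairing on it is the
form of $\calE_E$ followed by a generator of the free rank one $E$-module
$\mathrm{Hom}_{K[t]}(E,K(t)/K[t])$. The same description applies to
\[
q'=\Tr_{E[t]/K[t]}\bigl(\langle c(t-\theta)\rangle\calE_E\bigr),\qquad c\in E^\times,
\]
and we choose $c$ so that the two generators agree. The diagonal of the two
cokernels then defines a self-dual overlattice of $q\perp-q'$. By Karoubi's
theorem $W_A(K[t])=W_A(K)$ \cite{Oja}, we obtain
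\[
q(0)-q(1)=q'(0)-q'(1)=\Tr_{E/K}\bigl(\langle-c\theta,\,c(\theta-1)\rangle\calE_E\bigr)
\in F^{n+1}(K).
\]
Finally, a point $y$ of multiplicity $m$ in one of the two fibres contributes to
$q(0)$ or $q(1)$ a form on $\calE/\frakm_y^m\calE$. By sublagrangian reduction,
its Witt class is $0$ if $m$ is even, and is the transfer of a scalar multiple
of $\calE(y)$ if $m$ is odd.
\end{proof}

\subsection{Families of Level $n$}
A \emph{family} is a triple $(X,\Gamma,\calH)$ consisting of a smooth projective
$R$-scheme $X$, a finite $2$-group $\Gamma$ acting on it, and a
$\Gamma$-equivariant space $\calH$ over $X$. Its \emph{values} over a field
$L\supseteq K$ are the Witt classes of the fibres of $\calH$ at the $L$-points
of the stack $[X/\Gamma]$. The family has \emph{level $n$} if its values over
every $L$ lie in $F^n(L)$.

\begin{lem}\label{LM:families}
Let $K'/K$ be finite. Every element of $F^n(K')$ becomes a value of a family of
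level $n$ over some odd-degree extension of $K'$.
\end{lem}

\begin{proof}
Let $S^n(L)$ be the set of all values over $L$ of families of level $n$. Products
of families and changes of sign show that it is a group. Adding to $\Gamma$ a
factor $\mu_2$, which acts by the sign on a second copy of $\calH$, shows that
$I(L)S^n(L)\subseteq S^{n+1}(L)$. The family
$(X\times X,\Gamma\wr\Z/2,\mathrm{pr}_1^*\calH\perp\mathrm{pr}_2^*\calH)$ has as
values the transfers of values of $(X,\Gamma,\calH)$ from quadratic \'etale
algebras. So $S^n$ is stable under quadratic transfers.

Let $e=2$ if $(\sigma,\varepsilon)$ is of symplectic type, and $e=1$ otherwise.
We claim that spaces of reduced rank $e$ belong to $S^0$. Let $X_0$ be the
smooth projective $R$-scheme of summands of $A^2$ of reduced rank $e$, with
universal module $\calN$. The $\varepsilon$-hermitian forms on $\calN$ make up a
very ample line bundle $\calL$, whose generators are the unimodular forms.
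Indeed, \'etale locally they are the symmetric forms on a line, the alternating
forms on a plane, or the pairings between two lines. Choose general sections
$s_0,\dots,s_k$ of $\calL$ with no common zero. Their divisors have relative
normal crossings, so the pull-back $X$ of the coordinatewise squaring map
$\bbP^k\to\bbP^k$ along $(s_j):X_0\to\bbP^k$ is smooth. The group
$\Gamma=\mu_2^{k+1}$ acts on $X$ and on $\calO_X(1)$, and
$\calO_X(2)\cong\calL$. Thus $\calH=\calN(1)$ is an equivariant space. A space of
reduced rank $e$ over $L$ is given by a point of $X_0(L)$ and a trivialization
of $\calL$ at it. Adjoining square roots of the nonzero $s_j$ lifts these data
to an $L$-point of $[X/\Gamma]$. This proves the claim.

Any space over $L$ is a transfer of a space of reduced rank $e$ over an \'etale
$L$-algebra: take a largest \'etale algebra of self-adjoint endomorphisms
\cite[Theorem~4.1]{BGT}. Now let $\Omega$ be the fixed field of a $2$-Sylow
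subgroup of the absolute Galois group of $K'$. Its finite extensions are towers
of quadratic ones, so $F^n(\Omega)=S^n(\Omega)$. The lemma follows by passing to
a finite subextension.
\end{proof}

\begin{lem}\label{LM:quotient}
Let a finite $2$-group $\Gamma$ act on a smooth projective $R$-scheme $X$, and let
$X\to M_0$ be an invariant morphism of $R$-schemes. There are a smooth projective
$R$-scheme $M$ and a morphism $M\to M_0$ such that $M(L)$ and $[X/\Gamma](L)$ have
the same image in $M_0(L)$ for every field $L\supseteq K$.
\end{lem}

\begin{proof}
The image does not change if we replace $X$ with the projectivization of an
equivariant vector bundle, or with its blow-up along a smooth invariant centre.
In particular, we may assume that $\Gamma$ acts freely on a fibrewise dense open
set. If $\Gamma\ne1$, let $\iota$ be a central involution. Its fixed scheme is
smooth, and after blowing it up, it is a smooth relative divisor $D$. Then
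$X'=X/\iota$ is smooth and projective, with an action of $\Gamma'=\Gamma/\iota$.

The map $[X/\Gamma]\to[X'/\Gamma']$ is an isomorphism away from $D$. On $D$ it is
the $\mu_2$-gerbe $[D/\Gamma]\to[D/\Gamma']$. This gerbe is neutral over every
field, because $\iota$ acts by $-1$ on the normal line bundle of $D$. Thus every
$L$-point of $[X'/\Gamma']$ lifts, and we conclude by induction on $|\Gamma|$.
\end{proof}

\subsection{Approximation}

\begin{prp}\label{PR:approx}
For every unramified $x\in W_A(K)$ and every $n$, there is $h\in W_A(R)$ with
$x-h_K\in F^n(K)$.
\end{prp}

\begin{proof}
By induction, it is enough to assume that $x\in F^n(K)$ and to find $h$ with
$x-h_K\in F^{n+1}(K)$. By Proposition~\ref{PR:spread} and
Lemma~\ref{LM:families}, there is an odd-degree extension $K'/K$ such that
$x_{K'}$ is both a fibre of a space $\calE$ over a smooth projective scheme $M_0$
and a value of a family $(X,\Gamma,\calH)$ of level $n$.

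Let $X_1\to M_0\times X$ be the scheme of lagrangians of $\calE\perp-\calH$. It
is smooth and projective, and $\Gamma$ acts on it. A point $y\in M_0(L)$ lifts to
$[X_1/\Gamma]$ exactly when the class of $\calE(y)$ is a value of $\calH$.
Lemma~\ref{LM:quotient} therefore provides a smooth projective $M\to M_0$ such that
$\calE(y)\in F^n(L)$ for all $y\in M(L)$ and all $L\supseteq K$, together with a
point of $M(K')$ at which the fibre is $x_{K'}$.

Let $y\in M_K$ be the underlying closed point. As $[K':K]$ is odd, the map $\psi$
of Lemma~\ref{LM:reciprocity} sends every odd multiple of $[y]$ to the class of
$x$. By Proposition~\ref{PR:moving}(i), one such multiple is rationally
equivalent to $\sum_jn_j\,u_{j*}[T_j]_K$ with $T_j$ finite \'etale over $R$. Take
$h=\sum_jn_j\Tr_{T_j/R}(u_j^*\calE)$.
\end{proof}

\section{Purity for Witt Groups}\label{sec:Witt}

\begin{thm}\label{TH:Witt}
Every unramified class in $W_A(K)$ comes from $W_A(R)$.
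\end{thm}

If $R$ contains a field, it is a semilocal ring of a smooth variety, and the
theorem is part of the exactness of the Gersten--Witt complex \cite{SG1,SG2}. So
assume that $K$ has characteristic $0$ and that a prime $p$ lies in the Jacobson
radical of $R$. If $K$ is not formally real, then $F^n(K)=0$ for large $n$. The
next two lemmas serve to treat the real case.

For $\alpha$ in the real spectrum $\Sper R$, let $k_\alpha$ be the associated real
closed field. The group $W_\alpha=W_A(k_\alpha)/\mathrm{torsion}$ is zero or
infinite cyclic, and we write $\sgn_\alpha h$ for the image of $h$ in it. These
groups form a locally constant sheaf, of which $\sgn h$ is a section. This follows
from quantifier elimination and the fact that convex subrings of real closed
fields are henselian. Recall also that if $\alpha$ is a closed point, then every
element of $k_\alpha$ is bounded by an element of $R$, and that an open set
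containing the closed points of a closed set contains all of it.

\begin{lem}\label{LM:clopen}
There is $s\ge0$ such that every continuous function $\Sper R\to2^s\Z$ is the
signature of a unimodular quadratic form over $R$.
\end{lem}

\begin{proof}
Suppose $g\in R$ is positive on a closed set $Y$. By quasi-compactness, $ag>1$ on
$Y$ for some sum of squares $a$. Then $1+p(ag-1)$ is a unit that is positive on
$Y$ and negative wherever $g\le0$.

Taking for $Y$ a closed point, we see that every clopen set is a finite union,
and hence a finite disjoint union, of sets $U$ defined by the positivity of
finitely many units. By the Br\"ocker--Scheiderer theorem \cite[Chapter~V]{ABR},
$U=\{g_1>0,\dots,g_s>0\}$ with $s$ depending only on $R$, since the residue fields
of $R$ have bounded transcendence degree. Taking $Y=U$, we may replace the $g_j$
with units. The form $\bigotimes_j\langle1,g_j\rangle$ has signature $2^s$ on $U$
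and $0$ elsewhere.
\end{proof}

\begin{lem}\label{LM:reference}
If $\alpha$ is closed and $W_\alpha\ne0$, there is a space $h$ over $R$ such that
$|\sgn_\alpha h|$ is a power of $2$.
\end{lem}

\begin{proof}
Let $\kappa$ be the residue field at the support of $\alpha$. A generator of
$W_\alpha$ comes from a space $g$ over a finite extension $L\subseteq k_\alpha$ of
$\kappa$. Choose a Pfister form $\varphi$ over $L$ that is definite at the given
ordering and indefinite at the other orderings extending $\alpha$. The signature
of $\Tr_{L/\kappa}(\varphi g)$ at $\alpha$ is then $\pm$ a power of $2$. After
doubling this space and adding a hyperbolic one, it lives on a free module of
even rank. After scaling by a square, its Gram matrix lifts to an
$\varepsilon$-hermitian matrix $a$ over $A$. Let $a_0$ be a hyperbolic Gram matrix
of the same size. Then $a_0+pc^2a$ is unimodular for all $c\in R$, and it has the
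same signature at $\alpha$ as $a$ when $c$ is large in $k_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:Witt}]
Let $x$ be unramified. In Steps~1 and~2, we assume that the residue fields of $R$
are infinite.

\Step{1} Let $K_1$ be a finitely generated field of characteristic $0$. By the
Milnor conjecture \cite{OVV}, there is $n_0$ such that $I^{n_0}(L(\sqrt{-1}))=0$
for all finite $L/K_1$. Hence $I^n(L)$ is torsion-free and $I^{n+1}(L)=2I^n(L)$
for $n\ge n_0$. Taking $K_1=K$ and using Proposition~\ref{PR:approx}, we may
assume that $x=2^k\eta$ with $\eta\in W_A(K)$ and $k$ as large as we wish.

By theorems of Karpenko and Tignol \cite{Kar1,Kar2}, $W_A(K)$ embeds in
$W_A(K_1)$ for a finitely generated extension $K_1$ over which $A$ is split, or of
index at most $2$ in the symplectic case. By Morita theory and Jacobson's trace
forms, $W_A(K_1)$ embeds in the Witt group of $K_1$. So the torsion of $W_A(K)$ is
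killed by some $2^e$.

\Step{2} By Lemma~\ref{LM:reference}, the set where $W_\alpha\ne0$ is a finite
disjoint union of clopen sets $U_j$, with spaces $h_j$ over $R$ such that
$|\sgn h_j|=2^{c_j}$ on $U_j$. Take $k\ge e+s+c_j$ for all $j$, and $k\ge e$. Let
$\chi_j:\Sper K\to2^{e+s}\Z$ be $\sgn x/\sgn h_j$ on $U_j$ and $0$ elsewhere. As
$x$ is unramified, $\chi_j$ extends continuously to $\Sper R_\frakp$ for every
height one prime $\frakp$. By Scheiderer's purity theorem \cite{Sch}, such a
function extends continuously to $\Sper R$.

Lemma~\ref{LM:clopen} gives quadratic forms $q_j$ over $R$ of signature
$2^{-e}\chi_j$. Put $h=\sum_jq_jh_j$. All signatures of $2^{k-e}\eta-h_K$ vanish,
so this class is torsion \cite{LU}. Therefore $x=2^eh_K$.

\Step{3} In general, apply the above to $R(t)$. We get a space $h$ over
$R[t][1/g]$, for a unit $g$ of $R(t)$, whose generic class is $x_{K(t)}$. Take $P$
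of odd degree as in Lemma~\ref{LM:poly}. Comparing first residues, the
restriction of $h$ to $R[t]/(P)$ has class $x$ over $K[t]/(P)$. The Scharlau
transfer is a left inverse of scalar extension \cite[Proposition~7.1]{BFP}, so it
takes this restriction to a class in $W_A(R)$ extending $x$.
\end{proof}

\section{Descent of Isotropy}\label{sec:isotropy}

We begin with the dilation lemma. If $\frakj$ is an ideal, then
$\frakj^{\oplus m}$ denotes the set of $m$-tuples with entries in $\frakj$.

\begin{lem}\label{LM:dilation}
Let $B$ be a ring, $g\in B$ a nonzerodivisor, and $\frakj$ an ideal in the
Jacobson radical. Let $V$ be a $B$-scheme of finite type and $U\subseteq V$ an
affine open. Let $\pi$ be a $B$-morphism to $V$ from a neighbourhood of the zero
section of $\bbA^m_{B_g}$, with $\pi(0)\in U(B)$. Then for large $N$ and all
$y\in g^N\frakj^{\oplus m}$, the point $\pi(y)$ is defined, lies in $U(B)$, and is
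congruent to $\pi(0)$ modulo $\frakj$.
\end{lem}

\begin{proof}
There is a polynomial $q$ over $B_g$ with $q(0)=1$ such that $\pi$ maps
$\{q\neq0\}$ to $U$. The coordinates of $\pi$ are of the form $r_i/q^k$, with
$r_i(0)\in B$. Choose $N$ so that $g^N$ clears the denominators of all
coefficients of $q$ and the $r_i$.
\end{proof}

Let $V$ be the scheme of parabolic subgroups of a fixed type of a reductive
group, and let $B$ be a semilocal ring with $V(B)\ne\emptyset$. We use the
following facts from \cite[XXVI, \S\S4--5]{SGA3}. The map $V(B)\to V(B/J)$ is
surjective for every ideal $J$. The scheme $V_B$ contains open cells isomorphic
to affine space. If $B$ is an infinite field, then any finite subset of $V_B$ lies
in one such cell.

\begin{prp}\label{PR:gluing}
Let $R$ be any noetherian semilocal ring and $V$ an $R$-scheme as above. Suppose
that $V(k(\frakp))\ne\emptyset$ for every prime $\frakp$. Suppose also that $V$ has
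points $b_1$ over $R[t]/(P_1)$ and $b_2$ over $R[t]/(P_2)$, where $P_1,P_2$ are
monic of degrees $n,n+1$ and $P_1(0)\in R^\times$. Then $V(R)\ne\emptyset$.
\end{prp}

\begin{proof}
By noetherian induction, we may assume that $V$ has points over all proper
quotients of $R$. As $V$ is smooth, we may then assume that $R$ is reduced,
connected and not a field.

\Step{1} The residue fields at the minimal primes are infinite. Hence there are a
nonzerodivisor $f$ in the Jacobson radical and an open subscheme
$V^\circ\cong\bbA^m_{R_f}$ of $V$ that contains $b_1$ and $b_2$ over $R_f$.

A point of $V(R/f)$ lifts to an \'etale $R$-algebra $C_0$ with $C_0/f=R/f$. Put
$C=(1+fC_0)^{-1}C_0$ and $\Lambda=C_f$. The ring $C$ is reduced, semilocal and
faithfully flat over $R$, and has the same $f$-adic completion. Using a cell over
$C$, choose $v\in V(C)$ that sends the generic points of $\Spec C$ into $V^\circ$.
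Note that any $C$-point of $V$ lies in an affine open subscheme of $V$.

\Step{2} We construct a morphism $\pi$ to $V$ from an open subset of
$\bbA^1_\Lambda=\Spec\Lambda[s]$ containing the sections $0$ and $1$, such that
$\pi(0)=v$ and $\pi(1)\in V^\circ(\Lambda)$.

Let $O$ be the semilocalization of $C[s]$ at the maximal ideals containing
$s(s-1)$, and set
\[
D=O[t]/\bigl((1-s)\,tP_1+sP_2\bigr).
\]
This is a free $O$-module of rank $n+1$, with $D/(s)=C\times C[t]/(P_1)$ and
$D/(s-1)=C[t]/(P_2)$. Lift $(v,b_1,b_2)$ to $x\in V(D)$. The preimage of
$V\setminus V^\circ$ in $\Spec D_f$ misses the closed subschemes
$\Spec\Lambda[t]/(P_i)$, and the generic points of the remaining factor
$\Spec\Lambda$. By prime avoidance, some $\delta\in D_f$ vanishes on this preimage,
equals $1$ in both rings $\Lambda[t]/(P_i)$, and is a nonzerodivisor in the factor
$\Lambda$. Let $w\in D_f[1/\delta]^m$ be the coordinates of $x$, and let
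$\Delta\in O_f$ be the norm of $\delta$.

Over $\hat O=\Lambda[[s]]$, the algebra $D$ splits as $\hat O\times D'$, and
$\delta$ is a unit in $D'$. Let $x_0,\delta_0,w_0$ denote the components in
$\hat O$. Then $\delta_0$ is a nonzerodivisor, and $w_0\in\delta_0^{-k}\hat O^m$ for
some $k$. For $N\geq k$, the trace from $D$ to $O$ satisfies
\[
\Tr(\delta^{-N}w)\in\delta_0^{-N}w_0+\rho+s\hat O^m,\qquad
\Tr(\delta^{-N})\in\delta_0^{-N}+n+s\hat O,
\]
for some $\rho\in\Lambda^m$. Define
\[
\pi=\frac{\Tr(\delta^{-N}w)-\rho}{\Tr(\delta^{-N})-n}.
\]
At $s=1$, both $\Delta$ and the denominator equal $1$. So $\pi$ is a morphism to
$V^\circ$ near this section.

Near $s=0$, the formulas give $\pi-w_0\in s\delta_0^{N-k}\hat O^m$. Let $U$ be an
affine open containing $v$, and hence $x_0$. Apply Lemma~\ref{LM:dilation} to
$y\mapsto w_0+y$, with $g=\delta_0$ and $\frakj=s\hat O$. For large $N$, it shows
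that $\pi$ extends to a point of $U(\hat O)$ with value $v$ at $s=0$. Finally, let
$O_0=(1+s\Lambda[s])^{-1}\Lambda[s]$. The denominator of $\pi$ times $\Delta^N$ is a
unit of $O_0$, so $\pi$ is defined over $O_0[1/\Delta]$. As $\hat O$ is faithfully
flat over $O_0$, we have $O_0[1/\Delta]\cap\hat O=O_0$, and so $\pi\in U(O_0)$. Thus
$\pi$ extends to a neighbourhood of the zero section.

\Step{3} We find $v'\in V(C)$ and a nonzerodivisor $g\in fR$ such that
$v'\in V^\circ(C_g)$ and $R\to C/g^j$ is surjective for all $j$.

By Zariski's Main Theorem, $C$ is the semilocalization of a finite $R$-algebra
$\bar C$ at some of its maximal ideals. Call the remaining maximal ideals
\emph{outer}. The ring $C/f$ is a direct factor of $\bar C/f$. Let $e\in\bar C$ lift
the idempotent of the complementary factor, and put $z=f+e^2$. Then $zC=fC$, and
$z$ lies in no outer ideal.

Choose $q\in\Lambda[s]$ with $q(1)=1$ such that $\pi$ maps $\{q\ne0\}$ to $V^\circ$.
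We can write
\[
q=1+(zc)^{-l}\sum_{j\ge1}r_j(1-s)^j ,
\]
where $r_j,c\in\bar C$, and $c$ is a unit of $C$ lying in all outer ideals. Given
$N$, choose $d\in\bar C$ such that $s_0=1-c^{l+1}d$ lies in $z^NC$; this is possible
because $\bar C/z^N=C/z^N$. For large $N$, Lemma~\ref{LM:dilation} gives
$v'=\pi(s_0)\in V(C)$. Replacing $d$ with $d+z^i$ for a suitable $i\ge N$, we also
ensure that $q(s_0)$ is nonzero at each minimal prime of $C$. The element
\[
u=z\Bigl(z^l+\sum_{j\geq1} r_jc^{(l+1)j-l}d^j\Bigr)\in\bar C
\]
maps to $z^{l+1}q(s_0)$. It is thus a nonzerodivisor of $C$, and
$v'\in V^\circ(C_u)$.

Moreover, $u$ lies in no outer ideal, so $C/u^j=\bar C/u^j$ is finite over $R$. By
Nakayama's Lemma, $R\to C/u^j$ is surjective. Let $J=R\cap uC$. Completing the
isomorphism $R/J\cong C/u$ along $f$ shows that $J$ and $u$ generate the same ideal
of the common completion. By faithful flatness, $J$ is invertible and $JC=uC$. Let
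$g$ be a generator of $J$.

\Step{4} Let $w'\in C_g^m$ be the coordinates of $v'$. By Step~3, there is
$w''\in R_g^m=V^\circ(R_g)$ with $w''-w'\in g^NC^m$, for any given $N$. For large $N$,
Lemma~\ref{LM:dilation} shows that $w''$ extends to a $C$-point of an affine open
subscheme of $V$. Since $R_g\cap C=R$, it extends to an $R$-point.
\end{proof}

We return to a standard ring $R$.

\begin{thm}\label{TH:isotropy}
Let $h$ be a space over $R$ such that $h_K$ is the sum of a nonzero space $f$ and a
hyperbolic space. Then $h$ is the sum of a space $h_0$ and a hyperbolic space, with
$(h_0)_K\cong f$.
\end{thm}

\begin{proof}
Let $2r$ be the reduced rank of the hyperbolic summand, and let $V$ be the scheme of
totally isotropic summands of $h$ of reduced rank $r$. It is a scheme of parabolic
subgroups of the neutral component of the unitary group of $h$. By Witt
cancellation, it suffices to show that $V(R)\ne\emptyset$. As $V$ is proper, $R$ is
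regular and $V(K)\ne\emptyset$, there are points over all residue fields.

Suppose first that the residue fields of $R$ are infinite. By
Proposition~\ref{PR:moving}(i), $V$ has a point over a finite \'etale algebra of odd
degree. It also has one over a finite \'etale algebra whose degree is a power of
$2$. If $\sigma$ is unitary, take the centre of $A$. Over it, $V$ is a scheme of
flags of submodules, and Lemma~\ref{LM:modules} applies. Otherwise, the index of $A$
is a power of $2$ by the same lemma. Split $A$ by an \'etale algebra of that degree,
and then split the resulting symmetric or alternating form by adjoining square roots
of units.

Taking products of copies of these two algebras, we reach degrees $n$ and $n+1$ for
some $n\ge1$. A finite \'etale $R$-algebra is generated by a general element, which
is a unit. So Proposition~\ref{PR:gluing} applies.

In general, we now know that $V$ has a point over $R(t)$, hence over $R[t][1/g]$ for
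some unit $g$ of $R(t)$. Lemma~\ref{LM:poly} supplies $P_1$ and $P_2$, and we apply
Proposition~\ref{PR:gluing} once more.
\end{proof}

\section{Purity for Torsors}\label{sec:purity}

We say that \emph{purity holds} for $G$ if every unramified class in $\HH^1(K,G)$
comes from $R$. The ring $R$ remains standard until Theorem~\ref{TH:main}. We write
$\uAut(A,\sigma)$ for the group of automorphisms that fix the centre pointwise.

\begin{prp}\label{PR:hermitian}
Every unramified space over $K$ comes from a space over $R$. In particular, purity
holds for $\uU(A,\sigma)$.
\end{prp}

\begin{proof}
Let $f\ne0$ be unramified. By Theorem~\ref{TH:Witt}, there is a space $h$ over $R$
such that $h_K$ is the sum of $f$ and a hyperbolic space. Apply
Theorem~\ref{TH:isotropy}. The $\uU(A,\sigma)$-torsors are the $1$-hermitian spaces
of the same reduced rank as $A$.
\end{proof}

\begin{prp}\label{PR:adjoint}
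Purity holds for $\uAut(A,\sigma)$, and for the adjoint groups in
Theorem~\ref{TH:intro}(1).
\end{prp}

\begin{proof}
Let $S$ be the centre of $A$. An unramified torsor under $\uAut(A,\sigma)$ is an
algebra with involution $(B,\tau)$, with centre $S_K$, that extends over each
$R_\frakp$. By purity for the Brauer group \cite{Ces} and Lemma~\ref{LM:modules}, we
have $B\cong(B_0)_K$ for an Azumaya $S$-algebra $B_0$. If $S=R\times R$, we are done.
Otherwise, the Brauer group of $R$ injects into that of $K$, so $2[B_0]=0$ if $S=R$,
and the corestriction of $[B_0]$ vanishes if $S\ne R$. By
\cite[Theorems~3.1, 4.4]{Sal}, $B_0$ has an involution $\tau_0$ of the same kind as
$\tau$.

Now $\tau$ is adjoint to a rank one $\pm1$-hermitian space $f$ over
$(B_0,\tau_0)_K$. For each height one prime $\frakp$, the extension of $(B,\tau)$ to
$R_\frakp$ is likewise adjoint to a space over $R_\frakp$. Hence
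$\langle c_\frakp\rangle f$ is unramified at $\frakp$ for some $c_\frakp\in K^\times$,
and we can take $c_\frakp=1$ for almost all $\frakp$. Since $R$ is factorial, some
$c\in K^\times$ has the same valuation as $c_\frakp$ at every $\frakp$. By
Proposition~\ref{PR:hermitian}, $\langle c\rangle f$ extends to $R$, and its
endomorphism algebra extends $(B,\tau)$.

Purity passes from $G=\uAut(A,\sigma)$ to its neutral component $G^0$. Indeed, for a
$G$-torsor $E$ over $R$, the scheme $E/G^0$ is finite \'etale, so its $K$-points
extend. Purity also passes to products and to Weil restrictions along finite
\'etale maps. This covers the adjoint groups of classical type.

For type $G_2$, let $\mathbb{O}$ be an unramified octonion algebra over $K$. Suppose
that a proper composition subalgebra, for instance $K$, extends to $R$. Its
orthogonal complement is an unramified quadratic form, and so represents a unit of
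$R$ by Proposition~\ref{PR:hermitian}. The corresponding Cayley--Dickson double
again extends to $R$. After three steps we reach $\mathbb{O}$.
\end{proof}

For an $R$-torus $T$ with cocharacter sheaf $X_*(T)$, the valuations at the height
one primes define a map $\dv:T(K)\to\bigoplus_\frakp X_*(T)(k(\frakp))$ with kernel
$T(R)$.

\begin{prp}\label{PR:norms}
Let $H$ be a group as in Theorem~\ref{TH:intro}(1) whose centre $Q$ is a
quasi-trivial torus. Let $\mu:H\to T$ be a smooth homomorphism to a torus, with
reductive kernel. If $a\in T(K)$ lies in $T(R_\frakp)\mu(H(K))$ for every height one
prime $\frakp$, then $a\in T(R)\mu(H(K))$.
\end{prp}

\begin{proof}
If $R$ contains a field, this is a theorem of Panin \cite{Pan21}. So let $K$ have
characteristic $0$. For a field $L$, let $H(L)^\flat$ be the subgroup of elements
that are R-equivalent to $1$. The norm principle of P.~Gille and Merkurjev
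\cite{PG,Mer} states that $N_{L/K}\,\mu(H(L)^\flat)\subseteq\mu(H(K)^\flat)$ for
finite $L/K$. Put $\mathcal D=\dv\mu(H(K)^\flat)$. The analogous group over a finite
\'etale $R$-algebra is then mapped into $\mathcal D$ by corestriction.

Fix $\frakp$. By the Cartan decomposition over the completion of $R_\frakp$, the
$\frakp$-component of $\dv a$ is $\mu\lambda$ for a cocharacter $\lambda$ of
$H_{k(\frakp)}$. It suffices to show that the divisor $\mu\lambda\cdot\frakp$ lies in
$\mathcal D$. We do so for an odd multiple of it, and then for four times it.

\Step{1} The conjugacy class of $\lambda$ is defined over a connected finite
\'etale $R$-algebra having a prime above $\frakp$ with the same residue field. By
corestriction, we may assume that it is defined over $R$. Then $\mu\lambda$ extends
to a cocharacter $\nu$ of $T$. Let $V$ be the scheme of parabolic subgroups of the
type attached to $\lambda$. It has a point over $k(\frakp)$. By
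Proposition~\ref{PR:moving}(ii), an odd multiple of the closure of this point is a
sum of divisors of rational functions on subvarieties of $V$. Pushing forward to
$\Spec R$ gives
\[
m\,\frakp=\dv\prod_jN_{L_j/K}(\varphi_j),\qquad m\text{ odd},
\]
where $L_j/K$ is finite, $V(L_j)\ne\emptyset$ and $\varphi_j\in L_j^\times$. Over
$L_j$ there is a cocharacter $\lambda_j$ in the class of $\lambda$, and
$\nu(\varphi_j)=\mu(\lambda_j(\varphi_j))\in\mu(H(L_j)^\flat)$. By the norm
principle, $m\,\nu\cdot\frakp\in\mathcal D$.

\Step{2} The element $\mu\lambda$ depends only on the class of $\lambda$ in the
algebraic fundamental group, which fits in the exact sequence
\[
0\to X_*(Q)\to\pi_1(H)\to\pi_1(H^\ad)\to0 .
\]
Sections of $X_*(Q)$ over $k(\frakp)$ give elements of $\mathcal D$, because $Q$ is
quasi-trivial and connected finite \'etale $R$-algebras are factorial. The summands
of $\pi_1(H^\ad)$ that are not of type $A$ are killed by $4$. A factor of type $A$
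comes from an algebra $B$ with unitary involution, whose centre $S$ is finite
\'etale over $R$. The group $H^\ad_S$ has a factor $\uPGL_1(B)$. Twice the class of
$\lambda$ in our summand is the corestriction of its class in this factor. So we may
assume that $S=R$ and that the image of $\lambda$ in $H^\ad$ lies in $\uPGL_1(B)$.

The map $\uGL_1(B)\to H^\ad$ lifts to $H$: it lifts on the simply connected derived
group, and extensions of $\mathbf{G}_m$ by $Q$ split. Up to a central cocharacter,
$\lambda$ comes from $\uGL_1(B)$. Its reduced norm is then $t\mapsto t^l$, with $l$
divisible by the index of $B\otimes k(\frakp)$. As $\uGL_1(B)$ is rational, it
remains to find $b\in B_K^\times$ whose reduced norm has divisor $l\,\frakp$. Take a
finite $B/\frakp B$-module that is generically simple. By Lemma~\ref{LM:modules},
its class in $K_0(B)$ is zero. By the localization sequence, it is the boundary of
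an element of $K_1(B_K)$, and a power of this element is the required $b$.
\end{proof}

\begin{thm}\label{TH:main}
Let $R$ be a standard ring or any regular local ring with $2\in R^\times$. Then
purity holds for all the groups $G$ of Theorem~\ref{TH:intro}.
\end{thm}

\begin{proof}
We use two cases of the Grothendieck--Serre conjecture: tori over regular semilocal
rings \cite{CTS87}, and reductive groups over discrete valuation rings \cite{Guo}.
The latter extends to the groups in (2), since the $K$-points of a finite \'etale
scheme extend. By induction on the dimension, it implies that generically isomorphic
$G$-torsors over a regular local ring have isomorphic closed fibres.

\Step{1} Let $R$ be standard. By Propositions~\ref{PR:hermitian}
and~\ref{PR:adjoint}, only case (1) remains. Embed the centre $Z$ of $G$ in a
quasi-trivial torus $Q$, and put $H=(G\times Q)/Z$ and $T=Q/Z$. There are exact
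sequences
\[
1\to Q\to H\to G^\ad\to1,\qquad 1\to G\to H\xrightarrow{\mu}T\to1 .
\]
Let $\xi\in\HH^1(K,G)$ be unramified. Its image in $\HH^1(K,G^\ad)$ extends to $R$ by
Proposition~\ref{PR:adjoint}. The obstruction to lifting the extension to $H$ lies
in $\HH^2(R,Q)$, which is the Brauer group of a regular ring. It vanishes generically,
so it vanishes. Let $E$ be a lift. As $\HH^1(K,Q)=0$, the torsor $E_K$ is induced by
$\xi$. Thus $\mu_*E$ is generically trivial, hence trivial, and $E$ is induced by a
$G$-torsor over $R$.

After twisting by this torsor, $\xi$ is the boundary $\partial a$ of some $a\in T(K)$.
An extension of $\xi$ to $R_\frakp$ induces a generically trivial, hence trivial,
$H$-torsor. It is therefore the boundary of an element of $T(R_\frakp)$, which means
that $a\in T(R_\frakp)\mu(H(K))$. By Proposition~\ref{PR:norms}, we have
$\xi\in\partial\,T(R)$.

\Step{2} Let $R$ be an arbitrary regular local ring, which we may assume to have
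dimension at least $2$. An unramified class $\xi$ extends to a torsor $E$ over the
complement of $V(a,b)$, for some coprime $a,b\in R$. By \cite{Pop}, $R$ is a filtered
colimit of regular local rings $R_i$ essentially of finite type over $\Z$. We may
take the maps $R_i\to R$ to be local, so that each $R_i$ is standard.

For large $i$, the data $G,a,b,E$ descend to $R_i$. A common factor of $a$ and $b$ in
$R_i$ is a unit in $R$, and hence in $R_i$. So the descended torsor $E_i$ is defined
at all height one primes of $R_i$. By Step~1, it is generically isomorphic to a
torsor $E_i'$ over $R_i$. Both torsors are defined at the image of $\Spec K$ in
$\Spec R_i$, so their fibres at that point are isomorphic. The pull-back of $E_i'$
to $R$ therefore extends $\xi$.
\end{proof}

\end{document}
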